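# A Cayley fibration of a compact manifold with holonomy Spin(7)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compact 8-manifold with holonomy exactly $\mathrm{Spin}(7)$ that is fibred by Cayley submanifolds. The general fibre is a K3 surface, and every singular fibre has a single conical singularity.

## 1. Introduction

Can a $\mathrm{Spin}(7)$-manifold be fibred by Cayley submanifolds, with conically singular Cayleys as its singular fibres? This question motivated Moore's deformation theory [Mo], which extends that of McLean [Mc]. The main case is that of a compact manifold with full holonomy. The best previous results are the following.

* Englebert [E1, E2] proved stability theorems for Cayley fibrations with conical singularities. Following a programme of Kovalev [K2], he obtained compact examples of holonomy $G_2$. He notes that examples of full holonomy are lacking.
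* Trinca [T] constructed Cayley fibrations of the noncompact Bryant–Salamon manifold.
* Lin, Majewski and Rzemieniecki [LMR] proved that a Cayley fibration of a compact manifold with full holonomy must have singular fibres.

To our knowledge, no Cayley fibration of a compact manifold with full holonomy was known.

**Theorem A.** *There exist a compact 8-manifold $M$ with a torsion-free $\mathrm{Spin}(7)$-structure of holonomy exactly $\mathrm{Spin}(7)$, a smooth 4-manifold $B$ homeomorphic to $\#^4\overline{\mathbb{CP}}{}^2$, a union $\Gamma\subset B$ of 150 disjoint smooth 2-tori, and a continuous surjection $\pi:M\to B$ with the following properties.*

1. *Over $B\setminus\Gamma$, the map $\pi$ is a smooth fibre bundle. Its fibres are Cayley and diffeomorphic to a K3 surface.*
2. *Each fibre over $\Gamma$ is Cayley and is smooth except for one conical singularity, of rate $6/5$ in the sense of [Mo, Definition 3.2]. Its cone is $\mathrm{Spin}(7)$-equivalent to a nondegenerate quadric cone in $\mathbb C^3\subset\mathbb C^4$.*

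*Every sufficiently $C^6$-close $\mathrm{Spin}(7)$-structure on $M$ also has such a fibration.*

The proof has three parts.

First, we build $M$ from two asymptotically cylindrical pieces. Each is locally a Calabi–Yau fourfold with a holomorphic K3 fibration, but their complex structures do not match. The construction combines Kovalev's twisted connected sum [K1] with involutions, and is related to [KL] and to the proposal of [BS].

Second, we control the Ricci-flat metric at the nodes of the fibres. Call a nondegenerate critical point of a holomorphic function on a Kähler threefold **$\varepsilon$-round** if, in some unitary frame, its Hessian is a multiple of $\sum a_iz_i^2$ with $1\le a_i\le1+\varepsilon$. The shape matters, because very eccentric quadric cones have extra critical rates in $(0,1)$. We prove that all our nodes can be made arbitrarily round.

Third, we prove that fibrations with nearly round nodes persist under perturbation. The strategy follows [Mo] and [E2], but we give a complete proof of the statement we need.

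Calabi–Yau structures $(\omega,\Omega)$ are normalised as on $\mathbb C^n$. In dimension four they define the Cayley form $\Phi=\frac12\omega^2+\operatorname{Re}\Omega$, for which complex surfaces are Cayley. Throughout, $q(z)=z_1^2+z_2^2+z_3^2$.

## 2. The two pieces

### 2.1 Asymptotically cylindrical metrics

We use [HHN, Theorems D and E].

**Theorem 2.1 (Haskins–Hein–Nordström).** *Let $\overline W$ be a compact Kähler orbifold with a nowhere zero meromorphic volume form $\Omega$ having a simple pole along a divisor $D/\mathbb Z_m$. Suppose that $D$ is a connected manifold, that the normal bundle is $(\mathbb C\times D)/\mathbb Z_m$ with $\mathbb Z_m$ acting faithfully on both factors, and that the complement $W$ of the divisor is smooth.*

*Then the restriction to $W$ of any Kähler class contains a form $\omega$ such that $(\omega,\Omega)$ is Calabi–Yau and converges exponentially, with all derivatives, to a product structure on $(\mathbb R\times S^1\times D)/\mathbb Z_m$. Here $D$ carries the Ricci-flat metric in the restricted class. The form $\omega$ is determined by its class and its asymptotics.*

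In our cases $m\le2$, and the end is fibred by a holomorphic function $s\to\infty$, defined up to sign. We identify the end with the cylinder by a smooth equivariant trivialisation of this fibration near $s=\infty$. This changes the identification in [HHN] only by an exponentially small amount.

**Lemma 2.2.** *An exact, exponentially decaying real $(1,1)$-form $\gamma$ on $W$ equals $i\partial\bar\partial u$, where $u=b\log|s|+O(1)$ at infinity for some $b\in\mathbb R$.*

*Proof.* The Laplacian maps exponentially decaying functions onto those of integral zero. A cut-off of $\log|s|$ has compactly supported Laplacian with nonzero integral. So there is a $u$ of the stated form for which $\gamma-i\partial\bar\partial u$ is primitive. This form is closed, hence harmonic. It is exact and in $L^2$, so it vanishes, because $L^2$ harmonic forms on $W$ inject into de Rham cohomology [Lo]. ∎

### 2.2 A K3 surface that is a double plane in two ways

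In the K3 lattice $\Lambda=U^3\oplus E_8(-1)^2$, choose $H_1,H_2$ of square 2 in the first and second copies of $U$. Choose a real class $\kappa\perp H_1,H_2$ of square 2, so general that $\kappa^\perp\cap\Lambda=\mathbb ZH_1\oplus\mathbb ZH_2$.

No nonzero lattice vector is orthogonal to all three classes. By surjectivity of the period map, they are the classes of a hyperkähler triple $\omega_1,\omega_2,\omega_3$ on a K3 surface $S$. Consider the Calabi–Yau structures
$$S_1=(S,\ \omega_1,\ \omega_2+i\omega_3),\qquad S_2=(S,\ \omega_2,\ \omega_1-i\omega_3).$$
Since $\operatorname{Pic}S_j=\mathbb ZH_j$, the surface $S_j$ is a double plane $z^2=f_j(x)$ with $f_j$ a smooth sextic. The invariant part of $H^2(S;\mathbb R)$ under its covering involution $a_j$ is $\mathbb RH_j$.

By uniqueness of Ricci-flat metrics, $a_1$ acts on the triple by the signs $(+,-,-)$. It is therefore antiholomorphic on $S_2$, and it descends to an antiholomorphic involution of $\mathbb P^2$. In suitable coordinates, $f_2$ is real and $a_1$ acts on $S_2$ by $(x,z)\mapsto(\bar x,\bar z)$.

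### 2.3 Two threefolds

Choose smooth sextics $g_j$ such that $f_j,g_j$ span a Lefschetz pencil. This is a nonempty Zariski-open condition, so we can take $g_2$ real and close to $f_2$. Put
$$V_j=\{z^2=s^2f_j(x)+g_j(x)\},\qquad s\in\mathbb C.$$
Its compactification $Z_j$ is a smooth double cover of $\mathbb P^1\times\mathbb P^2$ branched in bidegree $(2,6)$. The fibre $s=\infty$, with coordinate $z/s$, is $S_j$ and is anticanonical.

A Lefschetz pencil of sextics has 75 singular members. So $s:V_j\to\mathbb C$ has 150 critical points, all nondegenerate, with distinct nonzero critical values. For $V_2$ no critical value is real, because $(s^2f_2+g_2)/(s^2+1)$ is close to $f_2$ for all real $s$.

Let $\ell>0$. Apply Theorem 2.1 to the class pulled back from $\mathcal O(1,1)$ and to the volume form asymptotic to $\ell\,\frac{ds}{s}\wedge\Omega_{S_j}$. This gives a metric $\omega_\ell$ on $V_j$.

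By uniqueness, the involution $s\mapsto-s$ of $V_1$ sends $(\omega_\ell,\Omega)$ to $(\omega_\ell,-\Omega)$. Complex conjugation on $V_2$ sends it to $(-\omega_\ell,\overline\Omega)$. Both involutions induce $a_1$ on the fibre at infinity.

### 2.4 Two fibred 8-manifolds with the same end

Let $E=\mathbb C/2\pi\ell(\mathbb Z+i\mathbb Z)$, with coordinate $w$. Define an involution $\iota$ by
$$\iota(s,x,z,w)=(-s,x,z,-w)\ \text{ on }V_1\times E,\qquad \iota(s,x,z,w)=(\bar s,\bar x,\bar z,\bar w-\pi\ell)\ \text{ on }V_2\times E.$$
In both cases it preserves the product Cayley form.

On $V_2\times E$ the involution is free. Let $(M_2,\Phi_2)$ be the quotient. It fibres over the smooth manifold $B_2=(\mathbb C\times E)/\iota$.

On $V_1\times E$ the involution fixes four smooth K3 fibres. Blow these up and take the quotient, obtaining a crepant resolution $M_1$. Define $B_1$ from $\mathbb C\times E$ in the same way. Then $M_1\to B_1$ is the pullback of the family $z^2=uf_1+g_1$ by the function $u=s^2$. In particular, it is a submersion over the four exceptional spheres.

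The same construction applied to $Z_1\times E$ compactifies $M_1$ as in Theorem 2.1, with $D=S_1\times E$ and $m=2$. For small $\tau>0$, the product Kähler class minus $2\pi\tau$ times the exceptional divisor of the blow-up descends to a Kähler class. We obtain a Calabi–Yau metric $\widehat\omega_\tau$ on $M_1$, with Cayley form $\Phi_1$, asymptotic to the product structure.

The discriminant in each $B_j$ consists of 75 disjoint tori. Near each torus the fibration is the product of $E$ with a piece of $V_j\to\mathbb C$.

To match the ends, take coordinates $(t,y_1,y_2,y_3)$ on $\mathbb R\times T^3$, where $y_i\in\mathbb R/2\pi\ell\mathbb Z$, and set
$$(s,w)=(e^{(t+iy_1)/\ell},\ y_2+iy_3)\ \text{ on }M_1,\qquad (s,w)=(e^{-(t+iy_2)/\ell},\ -y_1+iy_3)\ \text{ on }M_2.$$
In both cases the involution on $\mathbb R\times T^3\times S$ becomes
$$\iota(t,y_1,y_2,y_3,p)=(t,\,y_1+\pi\ell,\,-y_2,\,-y_3,\,a_1p).$$
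Put $e_i=dt\wedge dy_i+dy_j\wedge dy_k$ for cyclic $(i,j,k)$. The two limiting Calabi–Yau structures are
$$\big(\omega_1+e_1,\ (\omega_2+i\omega_3)\wedge(e_2+ie_3)\big),\qquad \big(\omega_2+e_2,\ (\omega_1-i\omega_3)\wedge(e_1-ie_3)\big).$$
They have the same Cayley form,
$$\Phi_\infty=\mathrm{vol}_S+\mathrm{vol}_{\mathbb R\times T^3}+\omega_1\wedge e_1+\omega_2\wedge e_2-\omega_3\wedge e_3.\tag{2.1}$$
On both ends the fibration is the projection to $(\mathbb R\times T^3)/\iota$. Joining the pieces along a neck of length $2T$ gives compact manifolds $M,B$ and a smooth map $\pi_0:M\to B$. Its discriminant $\Gamma$ consists of 150 tori.

**Proposition 2.3.** *Every torsion-free $\mathrm{Spin}(7)$-structure on $M$ has full holonomy. The base $B$ is homeomorphic to $\#^4\overline{\mathbb{CP}}{}^2$.*

*Proof.* The space $(\mathbb C\times E)/\pm1$ retracts to $E/\pm1=S^2$, so its resolution $B_1$ is simply connected. The fundamental group of the cross-section surjects onto $\pi_1(B_2)$. Hence $\pi_1(B)=1$. We have $\chi(B)=\chi(B_1)=6$, and $B$ contains four disjoint $(-2)$-spheres. Its intersection form is therefore negative definite of rank four, hence diagonal, and Freedman's theorem identifies $B$.

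The smooth fibres of $\pi_0$ are simply connected, and small discs transverse to $\Gamma$ lift to $M$. Thus $\pi_1(M)=\pi_1(B)=1$.

Let $\alpha\in H^2(M;\mathbb R)$. Its restriction to a fibre $S$ in the neck is $a_1$-invariant, so it lies in $\mathbb RH_1$. Now pull $\alpha$ back to $V_2$. The involution $s\mapsto-s$ of $V_2$ fixes the smooth fibre $s=0$ pointwise, so $\alpha$ and its pullback under this involution agree on every smooth fibre. At infinity the involution acts as $a_2$. Therefore $\alpha|_S\in\mathbb RH_2$ as well, and $\alpha|_S=0$.

A nodal fibre is homotopy equivalent to a smooth fibre with a 3-cell attached. So $\alpha$ vanishes on every fibre, and every fibre has $H^1=0$. By the Leray spectral sequence, $\alpha$ is pulled back from $B$. Hence $\alpha^3=0$, and $M$ has no Kähler metric.

By [J, Theorem 10.6.1], a torsion-free structure on a compact simply connected manifold has holonomy $\mathrm{Spin}(7)$, $\mathrm{SU}(4)$, $\mathrm{Sp}(2)$ or $\mathrm{SU}(2)\times\mathrm{SU}(2)$. The last three are Kähler. ∎

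## 3. Making the nodes round

**Theorem 3.1.** *Let $\varepsilon>0$. If $\ell$ is large, every critical point of $s$ on $(V_j,\omega_\ell)$ is $\varepsilon$-round. If $\tau$ is then small, every critical point in $V_1\times\{w\}$ is $2\varepsilon$-round for $\widehat\omega_\tau$, for every $w\in E$.*

We use two standard tools.

**(H)** A subharmonic function $g\not\equiv-\infty$ on $\mathbb C$ with $g\le b\log|s|+O(1)$ at infinity must have $b\ge0$, and is constant if $b=0$. For fixed $b$, these functions form a compact set in $L^1_{\rm loc}$ modulo constants. If $g_j\to g$ in $L^1_{\rm loc}$ and $s_j\to s$, then $\limsup g_j(s_j)\le g(s)$ (Hartogs' lemma).

**(S)** Let $\theta$ and $\theta+i\partial\bar\partial u_j$ be Kähler metrics with the same volume form. If $u_j\to0$ uniformly, then $u_j\to0$ in $C^\infty_{\rm loc}$. This is Savin's theorem [Sa], and it is uniform over compact families of $\theta$.

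The following lemma uses Błocki's Alexandrov-type argument [Bł].

**Lemma 3.2.** *Let $(J_j,\theta_j)$ be Kähler structures converging in $C^\infty_{\rm loc}$ on a connected manifold $Y$, and let $K\subset Y$ be compact. Let $u_j$ be bounded smooth functions with $\theta_j+i\partial\bar\partial u_j>0$ and $(\theta_j+i\partial\bar\partial u_j)^n/\theta_j^n\to1$ uniformly. Suppose that*
$$\sup_Yu_j-\max_Ku_j\to0,\qquad \min_Ku_j-\inf_Yu_j\to0.$$
*Then $\operatorname{osc}_Yu_j\to0$.*

*Proof.* The arithmetic–geometric mean inequality gives $\Delta_{\theta_j}u_j\ge-o(1)$. By the weak Harnack inequality, $\sup u_j-u_j\to0$ in measure on compact sets.

Let $x_j$ minimise $u_j$ on $K$, and fix a small $a>0$. On a coordinate ball of fixed radius $R$ about $x_j$, put $f=u_j+a|x-x_j|^2$. For large $j$, every covector of length at most $aR/2$ is the slope of a supporting plane touching $f$ from below at an interior point.

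On the set of these contact points, $D^2f\ge0$, and so
$$\det D^2f\le C\det(f_{k\bar l})^2\le C'.$$
The second inequality holds because $0\le i\partial\bar\partial f\le\theta_j+i\partial\bar\partial u_j$ there. By the area formula, the contact set has measure at least $c(a)>0$. On it, $u_j\le\inf u_j+aR^2+o(1)$. Together with the first paragraph this gives $\limsup\operatorname{osc}u_j\le aR^2$. Let $a\to0$. ∎

### 3.1 The semi-Ricci-flat form

Write $V=V_j$, $Z=Z_j$ and $\beta=i\,ds\wedge d\bar s$. Let $\omega_Z$ be a Kähler form in the chosen class. Let $\rho=\omega_Z+i\partial\bar\partial\psi$ be the fibrewise Ricci-flat form, normalised on each fibre by
$$\int\psi\,(\omega_Z^2+\omega_Z\wedge\rho+\rho^2)=0.\tag{3.1}$$
Define functions $A$ and $c$ by
$$\omega_\ell^3=3\ell^2A(s)\,\rho^2\wedge\beta,\qquad \rho^3=3c\,\rho^2\wedge\beta.\tag{3.2}$$
Up to a constant, $A$ is the squared Hodge norm of the relative holomorphic 2-form. It is independent of $\ell$, and $|s|^2A$ is smooth and positive at infinity. Near a critical value $s_0$, simultaneous resolution shows that $A$ is a smooth positive function of $\sqrt{s-s_0}$.

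We use the standard gluing description of Ricci-flat K3 metrics near a nodal fibre [L2, §2]; see also [Sp]. The metrics are obtained by gluing an Eguchi–Hanson space of scale $|s-s_0|^{1/4}$ into the orbifold Ricci-flat metric. We need these consequences:

* the diameters of the fibres are bounded;
* their curvature satisfies $|\mathrm{Rm}|\le C|s-s_0|^{-1/2}$;
* $\psi$ is continuous on $Z$, and on the nodal fibre it is the potential of the orbifold metric.

**Lemma 3.3.** *We have $|c|\le C|s-s_0|^{-3/2}$ near $s_0$, and $|c|\le C|s|^{-4}$ near infinity.*

*Proof.* The second bound holds because $\rho$ is smooth near the fibre at infinity. By (3.1), $\rho^3$ and $\omega_Z^3$ have the same fibre integral. So the fibre mean $\bar c$ of $c$ is bounded near $s_0$.

On each smooth fibre, Schumacher's identity [BCS] reads
$$-\Delta c=|\mathcal A|^2-W,\qquad W=-(\log A)_{s\bar s}.$$
Here $\mathcal A$ is the harmonic Kodaira–Spencer form. Thus $W$ is the mean of $|\mathcal A|^2$, and $W\le C|s-s_0|^{-1}$ by the description of $A$.

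Put $d=|s-s_0|^{1/4}$. The fibres are Ricci-flat with fixed volume and bounded diameter. Hence they are uniformly noncollapsed, and their Green functions are bounded by $C\operatorname{dist}^{-2}$. Bochner's formula and the mean value inequality on balls of radius $d$ give $|\mathcal A|^2\le Cd^{-4}W$. Splitting Green's integral at distance $d$ gives $|c-\bar c|\le Cd^{-2}W$. ∎

Choose a function $e(s)\ge|c|$ that is smooth off the critical values and obeys the bounds of Lemma 3.3. Its logarithmic potential $h$, with $h_{s\bar s}=e$, is continuous on $\mathbb C$ and equals $C\log|s|+O(1)$ at infinity.

Since $A$ is Hölder continuous, there is a $C^2$ function $U$ with $U_{s\bar s}=A$. The form
$$\theta_\ell=\rho+\ell^2A\beta=\omega_Z+i\partial\bar\partial(\psi+\ell^2U)$$
has the same cylindrical limit as $\omega_\ell$. Apply Lemma 2.2 after cutting off $\psi+\ell^2U$ on a compact set. This gives
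$$\omega_\ell=\theta_\ell+i\partial\bar\partial u_\ell,\qquad u_\ell=b_\ell\log|s|+O(1)\ \text{ at infinity},$$
with $u_\ell$ continuous on $V$ and smooth off the singular fibres.

**Proposition 3.4.** *Every sequence $\ell\to\infty$ has a subsequence along which $u_\ell$, after subtracting constants, converges uniformly on compact subsets of $V$ to a continuous function of $s$.*

*Proof.* Let $m^+(s)$ and $m^-(s)$ be the maximum and minimum of $u_\ell$ on the fibre over $s$. They are continuous.

Suppose that a $C^2$ function $\phi(s)$ touches $m^+$ from above at a regular value, and put $k=\phi_{s\bar s}$. At a contact point in $V$ we have $\omega_\ell\le\theta_\ell+k\beta$. Comparing volumes using (3.2) gives $k\ge-c\ge-e$.

If $\phi$ touches $m^-$ from below, then $\omega_\ell\ge\theta_\ell+k\beta$ at a contact point. If $k>-c$, the right side would be positive with larger volume than the left. Hence $k\le e$.

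It follows that $G_\ell^+=h+m^+$ and $G_\ell^-=h-m^-$ are subharmonic off the critical values. Being continuous, they are subharmonic on $\mathbb C$. Their growth coefficients $C\pm b_\ell$ are nonnegative, and hence both are at most $2C$. By (H), along a subsequence and modulo constants, both functions converge in $L^1_{\rm loc}$ and almost everywhere.

Let $s_*$ be a regular value at which both converge to the finite values of their limits. Take $Y=\{|s-s_*|<1/\ell\}$, and let $K$ be the fibre over $s_*$. In the coordinate $\ell(s-s_*)$, the forms $\theta_\ell$ converge to a product metric, and $\omega_\ell^3/\theta_\ell^3\to1$. Hartogs' lemma supplies the remaining hypotheses of Lemma 3.2. So $m^+(s_*)-m^-(s_*)\to0$.

Thus $G^+_\ell+G^-_\ell\to2h$ almost everywhere. After subtracting constants from $u_\ell$, we therefore have $G^\pm_\ell\to G^\pm$ with $G^++G^-=2h$. This identity holds everywhere, since both sides are subharmonic. The functions $G^\pm$ are upper semicontinuous with continuous sum, so they are continuous.

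Put $g=G^+-h$. Hartogs' lemma now gives $g-o(1)\le m^-\le m^+\le g+o(1)$, uniformly on compact sets. ∎

### 3.2 From uniform convergence to roundness

Li [L1], Conlon–Rochon [CR] and Székelyhidi [Sz1] constructed a complete Calabi–Yau metric $\omega_*=i\partial\bar\partial\phi_*$ on $\mathbb C^3$. With $\varrho^2=1+|q(x)|^2+|x|$, it satisfies
$$\phi_*=|q(x)|^2+|x|+O(\varrho^{2-\gamma})\quad\text{for some }\gamma>0,$$
and $1+\operatorname{dist}(0,x)$ is comparable to $\varrho$. Its volume form is the constant multiple of the Euclidean one that equals $3i\,dq\wedge d\bar q\wedge(i\partial\bar\partial|x|)^2$ along $q=0$. It is $\mathrm{SO}(3,\mathbb R)$-invariant, as also follows from the rigidity theorem [CS, Theorem 1.3]. Hence the critical point of $q$ is exactly round for $\omega_*$.

For compact threefolds, Li [L2] showed by gluing that $\omega_*$ models the nodes. For our noncompact $V$ we use Proposition 3.4 and the following local result.

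**Theorem 3.5 (Székelyhidi [Sz2, Proposition 7]).** *There are $\lambda\in(0,1)$ and $\sigma_0,\delta_0>0$ with the following property. Let $\omega=\sigma^2\omega_*$ with $\sigma\le\sigma_0$. Suppose that $\omega+i\partial\bar\partial u$ is a Kähler metric on $B_\omega(0,1)$ with volume form $\omega^3$, and that $\sup|u|<\delta_0$.*

*Then there are a constant $b>0$, a linear automorphism $g$ preserving $q$ up to scale, and a function $u'$ such that on $B_\omega(0,\lambda)$*
$$b\,g^*(\omega+i\partial\bar\partial u)=\omega+i\partial\bar\partial u',\qquad(\omega+i\partial\bar\partial u')^3=\omega^3,\qquad |u'|\le\lambda^2\sup|u|.$$

The description of $g$ comes from its construction there, as the flow of one of the linear vector fields of [Sz2, §2.1].

*Proof of Theorem 3.1, first assertion.* It suffices to argue along a subsequence as in Proposition 3.4. By Vey's volume-preserving Morse lemma [V], there are coordinates $x$ at the critical point in which $\Omega=\ell\,dx_1\wedge dx_2\wedge dx_3$ and $s-s_0$ is a holomorphic function of $q(x)$ with a simple zero.

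On $\{q=0\}=\mathbb C^2/\pm1$, a potential of the orbifold metric is a smooth even function. Change $x$ by an element of $\mathrm{SO}(3,\mathbb C)=\mathrm{PSL}(2,\mathbb C)$ and subtract the real part of an affine function. The potential then has the form $b_1|x|+O(|x|^2)$ with $b_1>0$.

Fix a small $R$ and consider the region $|x|\le CR^2$, $\ell|q|\le CR$. Use the continuity of $\psi$, Taylor's formula for $U$, and Proposition 3.4. They show that on this region $\omega_\ell$ has a potential
$$b_2\ell^2|q|^2+b_1|x|+O(R^4)+o(1)\qquad(\ell\to\infty),\tag{3.3}$$
where $b_2=A(s_0)\,|(ds/dq)(0)|^2$.

Choose $L,\sigma>0$ with $\sigma^2L=b_1$ and $\sigma^2L^4=b_2\ell^2$. Then $\sigma\to0$. The pullback of $\sigma^2\omega_*$ by $x\mapsto Lx$ also has a potential of the form (3.3), and its ball of radius $R$ lies in our region.

The two volume forms agree exactly. Indeed, both are constant multiples of the Euclidean one. By (3.2), both are asymptotic to $3b_2\ell^2b_1^2\,i\,dq\wedge d\bar q\wedge(i\partial\bar\partial|x|)^2$ as $x\to0$ along $q=0$.

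After dividing by $R^2$, Theorem 3.5 applies with $\sup|u|\le CR^2+o(1)$. Apply it, multiply by $\lambda^{-2}$, and repeat until the scale factor of $\omega_*$ lies in $(\sigma_0,\sigma_0/\lambda]$. The bound on $u$ never increases, and these operations do not change the roundness of the critical point.

By (S), the final metric at $0$ is as close as we like to a multiple of $\omega_*$, provided $R$ is small and then $\ell$ is large. ∎

*Proof of Theorem 3.1, second assertion.* Fix $\ell$, and let $\widehat\omega_0$ be the product metric on $V_1\times E$. By the Poincaré–Lelong formula and Lemma 2.2, away from the fixed surfaces we have $\widehat\omega_\tau=\widehat\omega_0+i\partial\bar\partial u_\tau$, where
$$u_\tau=b_\tau\log|s|+O(1)\ \text{ at infinity},\qquad u_\tau=\tau\log(|s|^2+|w-w_k|^2)+O(1)$$
near the fixed surface over $(0,w_k)$. The $O(1)$ terms may depend on $\tau$.

Let $m^\pm(s)$ be the extrema of $u_\tau$ on the compact level sets of $s$. The two metrics have equal volume forms, and $(\widehat\omega_0+k\beta)^4=(1+k\operatorname{tr}\beta)\,\widehat\omega_0^4$. The contact argument of Proposition 3.4 shows that $m^+$ and $2\tau\log|s|-m^-$ are subharmonic outside a finite set. They are locally bounded above, so they extend subharmonically to $\mathbb C$.

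Their growth coefficients $b_\tau$ and $2\tau-b_\tau$ are nonnegative, so both tend to zero. By (H), both functions converge to zero in $L^1_{\rm loc}$ modulo constants.

Let $Y$ be the preimage of a fixed small disc about a critical value. Along a subsequence, Hartogs' lemma gives the hypotheses of Lemma 3.2, with $K$ almost any level set of $s$. So $\operatorname{osc}_Yu_\tau\to0$, and (S) gives $\widehat\omega_\tau\to\widehat\omega_0$ in $C^\infty_{\rm loc}(Y)$. ∎

## 4. Stability near a nearly round node

Let $s$ be a proper holomorphic map from a threefold $\mathcal V$ to a disc. Assume that its smooth fibres $X_s$ are K3 surfaces, and that it has a single critical point $p\in X_0$, which is nondegenerate. Give $X=\mathcal V\times E$ any Calabi–Yau structure, not necessarily a product, with Cayley form $\Phi$.

**Theorem 4.1.** *There is a universal $\varepsilon_0>0$ with the following property. Suppose that $p$ is $\varepsilon_0$-round in $\mathcal V\times\{w\}$ for every $w$. Fix a sufficiently small $\eta>0$. If $\Phi'$ is a smooth $\mathrm{Spin}(7)$-structure and $\delta=\|\Phi'-\Phi\|_{C^6}$ is sufficiently small, then there is a continuous map $\Psi:\{|s|\le\eta\}\to X$ such that:*

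* **(a)** *$\Psi$ embeds each $X_s\times\{w\}$ as a $\Phi'$-Cayley submanifold. It is smooth if $s\ne0$, and has one conical singularity as in Theorem A if $s=0$.*
* **(b)** *On $\{s=0\}$, the map $\Psi$ is injective and Lipschitz.*
* **(c)** *As $\delta\to0$, the map $\Psi$ tends to the inclusion uniformly. On compact subsets of $\{s\neq0\}$ it converges in $C^1$, and fibrewise in $C^{1,\alpha}$.*
* **(d)** *On $\{s\ne0\}$, the map $\Psi$ is a local diffeomorphism.*

### 4.1 Linear theory

Choose coordinates $z$ at $p$ with $s=q(z)$, and write $p_w=(p,w)$. Extend $r=|z|$ to a positive function on $\mathcal V\setminus\{p\}$. Fix a product Hermitian metric on $X$ that is Euclidean in $(z,w)$. We use it to define normal bundles, graphs and norms.

The norm of $C^{k,\alpha}_\lambda$ is the supremum of $r^{-\lambda}$ times the scale-invariant $C^{k,\alpha}$ norm on balls of radius comparable to $r$. After rescaling, these balls in $X_s$ have geometry bounded independently of $s$. As $s\to0$, the possible rescaled limits of $X_s$ are
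$$X_0,\qquad C=\{q=0\},\qquad Q=\{q=e^{i\theta}\}.$$
We regard $C$ and $Q$ as subsets of $\mathbb C^3\subset\mathbb C^4$, with the constant Cayley form $\Phi(p_w)$.

On each of these surfaces, the normal bundle has a holomorphic frame $n_s,n_w$ dual to $ds,dw$. The two vectors are orthogonal, with $|n_s|\asymp r^{-1}$ and $|n_w|=1$.

Let $D$ be the linearised Cayley operator. Its complexification is
$$\bar\partial+\bar\partial^*:\Omega^{0,0}(N)\oplus\Omega^{0,2}(N)\to\Omega^{0,1}(N)$$
by [Mo, Proposition 2.5]. Hence holomorphic normal fields lie in $\ker D$, and
$$Dv=0\ \Longrightarrow\ \bar\partial^*\bar\partial v^{1,0}=0.\tag{4.1}$$
On a smooth fibre, $D$ is surjective with kernel $\mathbb Cn_s\oplus\mathbb Cn_w$, so its real index is four.

At $p_w$ write $\mathfrak{spin}(7)=\mathfrak{su}(4)\oplus\mathfrak m$. The space $\mathfrak m$ has dimension six, and its nonzero elements are multiples of complex structures anticommuting with $i$. Let $\mathfrak l\subset\mathfrak{gl}(4,\mathbb C)$ be a complement to the stabiliser of $C$. It has real dimension 16, the dimension of the space of conics in $\mathbb P^3$.

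The map $(m,l)\mapsto((m+l)z)^\perp$, from $\mathfrak m\oplus\mathfrak l$ to normal fields on $C$, is injective. Indeed, if the image vanishes, replacing $z$ by $iz$ shows that $(mz)^\perp=(lz)^\perp=0$. Then $l=0$, and $m$ preserves the span $\mathbb C^3$ of $C$. Since $\mathbb C^3$ has no quaternionic structure, $m=0$.

**Lemma 4.2.** *For small $\varepsilon_0$, the homogeneous solutions of $Dv=0$ on $C$ with rates in $[-3/2,6/5]$ are exactly:*

* *$\mathbb Cn_s$, of rate $-1$ and real dimension 2;*
* *the translations, of rate $0$ and real dimension 8;*
* *the fields $((m+l)z)^\perp$, of rate $1$ and real dimension 22.*

*Proof.* The rates are the negatives of the eigenvalues of a self-adjoint Dirac operator on the link [Mo, Proposition 4.1]. They therefore vary continuously with the cone. Since the listed solutions always exist, it suffices to treat the round cone. That case is [E1, Example 2.26]; we recall the count.

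Put $\nu=\lambda+1$. By [Mo, Proposition 4.4], complexified solutions of rate $\lambda$ correspond to solutions of
$$\bar\partial v=(\nu+j)v',\qquad2\bar\partial^*v'=(\nu-j)v\qquad(j\in\mathbb Z)$$
on the round conic, in line bundles of degree $d=2j-2$ or $d=2j$.

Holomorphic sections contribute dimensions $1,4,8$ at $\nu=j=0,1,2$. Harmonic $(0,1)$-forms contribute the same dimensions at $\nu=-j=0,1,2$. By [Mo, Theorem 5.5], all remaining solutions have
$$\nu^2=j^2+2k(k+|d+1|),\qquad k\ge1,$$
with multiplicity $2k+|d+1|$. These contribute six dimensions at each of $\nu=\pm2$, and otherwise have $\nu^2\ge5$. Since $\sqrt5-1>6/5$, the lemma follows. ∎

Set $\mu=6/5$ and $P=\mathbb C^3\oplus\mathfrak m\oplus\mathfrak l$, so that $\dim P=28$. On $Q$, define the 32-dimensional space
$$\mathcal K=\mathbb Cn_s\oplus\mathbb Cn_w\oplus\{(a+(m+l)z)^\perp:(a,m,l)\in P\}.$$

**Lemma 4.3.** *The spaces of solutions of $Dv=0$ with $|v|=O(r^\lambda)$ are as follows.*

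| | $\lambda=-3/2$ | $\lambda=-1/2$ | $\lambda=\mu$ |
|---|---|---|---|
| on $C$ | $0$ | $0$ | $0$ |
| on $Q$ | $0$ | $\mathbb Cn_s$ | $\mathcal K$ |
| on $X_0$ | $\mathbb Cn_s\oplus\mathbb Cn_w$ | $\mathbb Cn_w$ | $0$ |

*On $C$, a solution that is $O(r^{-3/2}+r^{-1/2})$ lies in $\mathbb Cn_s$.*

*Proof.* On $C$, separate variables.

On $Q$ with $\lambda=-3/2$, and on $X_0$ with $\lambda=-1/2$, integrate (4.1) by parts, as in [Mo, Proposition 3.15]. The boundary term is $O(r^{2\lambda+2})$ and tends to zero. So $ds(v)$ and $dw(v)$ are holomorphic functions. On $Q$ both decay, so they vanish. On $X_0$ they extend by normality and are constant, and $ds(v)=O(r^{1/2})$ forces $ds(v)=0$.

When the weight crosses a rate, the dimension of the kernel changes by at most the multiplicity of that rate [LM]. The displayed solutions attain the resulting upper bounds. Finally, $n_w$ is not $O(r^\mu)$ on $X_0$. ∎

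### 4.2 Construction of the fibres

For a Cayley form $\Theta$ near $\Phi(p_w)$, choose $A_w(\Theta)\in\mathrm{GL}(8,\mathbb R)$ smoothly so that
$$A_w(\Theta)^*\Theta=\Phi(p_w),\qquad A_w(\Phi(p_w))=I.$$
For small $\xi=(a,m,l)\in P$, consider the affine map
$$p_w+\zeta\longmapsto p_w+a+A_w\big(\Phi'(p_w+a)\big)\,e^me^l\zeta.\tag{4.2}$$
Use a fixed cut-off to extend it to a diffeomorphism $\chi_\xi$ that is the identity away from $p_w$. Then $(\chi_\xi^*\Phi')(p_w)=(e^l)^*\Phi(p_w)$. In particular, **every complex plane is Cayley for this form at $p_w$**.

Let $\mathcal F(w,\xi,v)=0$ be the Cayley equation, with respect to $\chi_\xi^*\Phi'$, for the graph of a normal field $v$ over $X_s\times\{w\}$. As in [Mo, Propositions 2.2 and 2.3], it is obtained by evaluating the form that detects Cayley planes on the tangent plane of the graph, and projecting to a rank-four bundle. For small data it is equivalent to the Cayley condition. We trivialise the $w$-dependence of all spaces locally in $w$.

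On rescaled balls, $\mathcal F$ is a smooth function of $v/r$, $\nabla v$ and the ambient form, with bounds independent of $s$. Thus $\mathcal F(w,\xi,v)-\mathcal F(w,\xi,0)$ has weight $\mu-1$ when $v$ has weight $\mu>1$. The property in bold gives $\mathcal F(w,\xi,0)=O(r)$, which also has weight $\mu-1$, since $\mu<2$. Both observations apply equally to derivatives in $(w,\xi,v)$ and to variations of $\Phi'$.

Consequently, on a fixed neighbourhood of $(\xi,v)=0$, the map
$$\mathcal F:E\times P\times C^{1,\alpha}_\mu\to C^{0,\alpha}_{\mu-1}$$
is bounded in $C^2$, uniformly in $s$. It is within $C\delta$ in $C^1$ of the corresponding map for $\Phi$. The latter vanishes at $(w,0,0)$, where its derivative in $(\xi,v)$ is
$$L(\xi,v)=D(v+\widehat\xi^{\,\perp}).$$
Here $\widehat\xi$ is a vector field equal, near $p_w$, to $a+(m+l)\zeta+O(|a||\zeta|)$.

For $s\neq0$ put $r_s=|s|^{1/2}$, and call $X_s\cap\{r\le2r_s\}$ the *neck*. Rescaling identifies it with a fixed part of $Q$. Let $G(v)\in\mathcal K$ be the $L^2$ projection of $r_s^{-\mu}v$ to $\mathcal K$ on this region. Elements of $\mathcal K$ are analytic, so they are determined by their restrictions there. For $s=0$, omit $G$.

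**Lemma 4.4.** *For small $\eta$ and all $|s|\le\eta$,*
$$|\xi|+\|v\|_{C^{1,\alpha}_\mu}\le C\big(\|L(\xi,v)\|_{C^{0,\alpha}_{\mu-1}}+|G(v)|\big).$$
*For $s\ne0$, the map $(L,G)$ is an isomorphism.*

*Proof.* Otherwise there is a sequence with $s_j\to0$ and $w_j$ convergent, for which the left side is 1 and the bracket tends to zero. Pass to a limit $(\xi,v)$ on $X_0$.

The field $v+\widehat\xi^{\,\perp}$ is bounded and lies in $\ker D$, so it is a multiple of $n_w$. Comparing terms of rate 0 at $p$ shows that this multiple and $a$ both vanish. Comparing terms of rate 1 gives $m=l=0$. Thus $\xi=0$ and $v=0$.

It follows that $\|Dv_j\|\to0$. By the Schauder estimates there are points at which $|v_j|\ge cr^\mu$, and at these points $r\to0$. Rescaling gives a nonzero $O(r^\mu)$ solution either on $C$, or on $Q$ with $G(v)=0$. Both contradict Lemma 4.3.

For $s\ne0$, the index of $(L,G)$ is $28+4-32=0$. ∎

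For $s\ne0$, the implicit function theorem now gives a unique small solution of $\mathcal F=0$, $G=0$. It is smooth, depends smoothly on $(s,w)$, and satisfies
$$\|(\xi,v)\|+\|\partial_w(\xi,v)\|\le C\delta\quad\text{in }P\times C^{1,\alpha}_\mu,\tag{4.3}$$
uniformly in $s$.

As $s\to0$, subsequences converge to a small solution on $X_0$. The estimate of Lemma 4.4 at $s=0$ shows that this solution is unique. So it is the full limit, and it inherits (4.3), with the derivative bound read as a Lipschitz bound.

Define $\Psi$ on each fibre to be the graph map of $v$ followed by $\chi_\xi$. It is continuous, including at the nodes, because $|v|\le C\delta r^\mu$.

On $X_0$, elliptic regularity on rescaled annuli gives $\nabla^kv=O(r^{\mu-k})$ for all $k$. The tangent cone is the image of $e^lC$ under the $\mathrm{Spin}(7)$-isomorphism $A_we^m$. This proves (a).

By (4.3), the restriction of $\Psi$ to $X_0\times E$ differs from the inclusion by a map with Lipschitz constant $O(\delta)$. Intrinsic and ambient distances on $X_0\times E$ are comparable, so (b) follows. Part (c) follows from (4.3) and smooth dependence on parameters.

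### 4.3 Proof of (d)

Fix $s\neq0$, and let $D'$ be the $v$-derivative of $\mathcal F$ at the solution. It differs from $D$ by $O(\delta)$ in the scale-invariant norms, and it has index four. Normal variation of the Cayley fibres defines a linear map
$$(\dot s,\dot w)\longmapsto k_{\dot s,\dot w}\in\ker D'.$$
We show that this map is injective, and that nonzero elements of $\ker D'$ vanish nowhere. Together these statements say that $d\Psi$ is invertible.

*Step 1: injectivity.* Identify nearby necks by the scalings $z\mapsto(s'/s)^{1/2}z$, whose normal velocity is $\dot s\,n_s$. Dots will denote derivatives of the solution in the direction $(\dot s,\dot w)$. Put
$$\mathcal N=\frac{|\dot s|}{r_s}+|\dot w|+|\dot a|+r_s(|\dot m|+|\dot l|),\qquad k_0=\dot s\,n_s+\dot w\,n_w+(\dot a+(\dot m+\dot l)z)^\perp.$$
Use the $L^2$ norm on the rescaled neck. Then $k_0\in\mathcal K$ and $\|k_0\|\asymp\mathcal N$.

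On the neck, $|v|\le C\delta r_s$ and $|\nabla v|\le C\delta$. Differentiating (4.2) and the graph map gives
$$k_{\dot s,\dot w}=k_0+\dot v+O\big((\delta+r_s)\mathcal N+\delta\|\dot v\|\big).$$
The term $r_s\mathcal N$ accounts for the derivative of $A_w$. Differentiating $G(v)=0$ shows that the projection of $\dot v$ to $\mathcal K$ is $O(\delta\mathcal N)$.

Suppose that $k_{\dot s,\dot w}=0$. The displayed formula first gives $\|\dot v\|\le C\mathcal N$. Projecting it to $\mathcal K$ then gives $\mathcal N\le C(\delta+r_s)\mathcal N$. For small $\delta$ and $\eta$, this forces $\dot s=\dot w=0$.

*Step 2: no zeros.* Write a normal field as $k=k'+k''$, with $k'$ in the direction of $n_s$ and $k''$ in the direction of $n_w$. Choose $x_*(s)\in X_s$ continuously, with $x_*(0)\ne p$. Let
$$\mathcal H=\{k\in\ker D':k''(x_*)=0\}.$$
We claim that for small $\eta$ and $\delta$,
$$|k''|<|k'|\ \text{ everywhere, for every }0\ne k\in\mathcal H.\tag{4.4}$$

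Suppose not. Take $s_j,\delta_j\to0$ and fields $k_j$ violating (4.4) at points $x_j$. Put $r_j=r(x_j)$ and
$$W_j=(r/r_j)^{-3/2}+(r/r_j)^{-1/2}.$$
Let $y_j$ maximise $|k_j|/W_j$, and normalise so that $|k_j(y_j)|=1$. Rescale by $r(y_j)$ and pass to a nonzero limiting solution $k$. After taking a subsequence there are three cases, each settled by Lemma 4.3.

* If $r(y_j)/r_j\to0$, then $k$ lives on $C$ or $Q$ and is $O(r^{-3/2})$. Hence $k=0$, a contradiction.
* If $r(y_j)/r_j\to\infty$, then $k$ lives on $C$ or $X_0$ and is $O(r^{-1/2})$. On $X_0$ it also satisfies $k''(x_*)=0$. Again $k=0$.
* If the ratio has a finite positive limit, then $k=O(r^{-3/2}+r^{-1/2})$. On each of $C$, $Q$ and $X_0$ it is a nonzero multiple of $n_s$; on $X_0$ we use $k''(x_*)=0$. The points $x_j$ subconverge to a smooth point at which $|k''|\ge|k'|$, which is impossible.

This proves (4.4). In particular, evaluation of $k'$ at a point is injective on $\mathcal H$, so $\dim\mathcal H\le2$ and $\dim\ker D'\le4$. Since the index is four, both are equalities.

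By (4.3), we have $k_{0,\dot w}=\dot w\,n_w+O(\delta|\dot w|)$ uniformly on $X_s$. For $\dot w\neq0$, these fields satisfy $|k''|>|k'|$ everywhere. So at every point their values span a 2-plane transverse to the values of $\mathcal H$. Evaluation of $\ker D'$ at any point is therefore an isomorphism. This completes the proof of Theorem 4.1. ∎

## 5. Proof of Theorem A

Use Theorem 3.1 to fix $\ell$, and then $\tau$, so that every node in $M_1$ and $M_2$ is $\varepsilon_0$-round. Only the neck length $T$ remains to be chosen.

### 5.1 The torsion-free structure

We use Joyce's method [J, Chapter 13], which is short here because the geometry stays bounded.

By (2.1), the closed form $\Phi_j-\Phi_\infty$ decays exponentially on each end. Integrating in $t$ gives it an exponentially decaying primitive. Cutting off these primitives in the middle of the neck produces a closed 4-form $\Phi_T+\varphi$ on $M$. Here $\Phi_T$ is a $\mathrm{Spin}(7)$-structure, equal to $\Phi_j$ away from the middle of the neck, and $\varphi$ is exponentially small in $T$ in every Sobolev norm. The structures $\Phi_T$ have bounded geometry, uniformly in $T$.

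Anti-self-dual 4-forms are tangent to the space of Cayley forms. So there is a smooth pointwise map $R$, vanishing to second order, such that $\Phi_T+\gamma+R(\gamma)$ is a Cayley form for each small anti-self-dual $\gamma$.

For a 4-form $\alpha$ with coexact part $\alpha_c$, put $\Pi\alpha=\alpha_c-*\alpha_c$. Then $\Pi\alpha$ is anti-self-dual, $d\Pi\alpha=d\alpha$, and $\|\Pi\alpha\|_{L^2}\le2\|\alpha\|_{L^2}$. On anti-self-dual forms, $d$ controls $d^*$. Local elliptic estimates therefore bound $\Pi$ on the Sobolev space $H^{11}$, independently of $T$.

The space $H^{11}$ is an algebra and embeds in $C^6$, with uniform constants. For large $T$, the contraction principle gives an exponentially small solution of
$$\gamma=\Pi(\varphi-R(\gamma)).$$
It is smooth by elliptic regularity. The Cayley form $\Phi'=\Phi_T+\gamma+R(\gamma)$ is closed, hence torsion-free, and
$$\|\Phi'-\Phi_T\|_{C^6}\to0\qquad(T\to\infty).\tag{5.1}$$
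By Proposition 2.3, its holonomy is exactly $\mathrm{Spin}(7)$.

### 5.2 The fibration

Near each component of $\Gamma$, the structure $\Phi_T$ is a fixed Calabi–Yau structure. By (5.1), Theorem 4.1 applies for large $T$. It gives a map $\Psi_{\rm nod}$ over disjoint tubes $|s-s_0|\le\eta$.

Outside the tubes $|s-s_0|<\eta/4$, neighbourhoods of the fibres of $\pi_0$ form a precompact family. Every limit as $T\to\infty$ is a smooth holomorphic K3 fibration in a Calabi–Yau fourfold. In each limit, $D$ is surjective and its kernel is the tangent space of the base.

The implicit function theorem therefore applies uniformly there. Over each fibre it gives a unique small $\Phi'$-Cayley graph $v$ with $\int d\pi_0(v)=0$. These graphs define a smooth map $\Psi_{\rm reg}$ that is $C^1$-close to the inclusion. By local uniqueness, every sufficiently small Cayley graph over an interior fibre belongs to this family.

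Hence, over $\eta/3\le|s-s_0|\le\eta$, the map $\Psi_{\rm reg}^{-1}\circ\Psi_{\rm nod}$ takes fibres to fibres and is $C^1$-close to the identity. Interpolate it to the identity through such maps, first on the base and then along the fibres. This joins $\Psi_{\rm nod}$ to $\Psi_{\rm reg}$ and gives a continuous map $\Psi:M\to M$, uniformly close to the identity, with three properties:

* it embeds every fibre of $\pi_0$ as a $\Phi'$-Cayley submanifold of the required type;
* it is a local diffeomorphism on the connected dense open set $M^*=M\setminus\pi_0^{-1}(\Gamma)$;
* it is injective and Lipschitz on $\pi_0^{-1}(\Gamma)$.

It remains to prove that $\Psi$ is bijective. It has degree one, so it is surjective. Its Jacobian has constant sign on $M^*$, and the compact set $\Psi(\pi_0^{-1}\Gamma)$ has measure zero. Every point outside that set therefore has exactly one preimage. Since $\Psi|_{M^*}$ is an open map, it is injective.

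Suppose that $\Psi(x)=\Psi(x')$ with $x\notin M^*$ and $x'\in M^*$. Choose $x_j\to x$ with $x_j\in M^*$. By openness at $x'$, there are $x_j'\to x'$ with $\Psi(x'_j)=\Psi(x_j)$. This contradicts injectivity on $M^*$.

Thus $\Psi$ is a homeomorphism, and $\pi=\pi_0\circ\Psi^{-1}$ is the required fibration. This subsection used only the smallness of $\|\Phi'-\Phi_T\|_{C^6}$, so it applies to all nearby $\mathrm{Spin}(7)$-structures as well. ∎
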